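\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\oD}{\overline{\mathcal{D}}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\GL}{GL}
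\DeclareMathOperator{\Ham}{Ham}

\begin{document}

\title[Integral splitting of Hamiltonian fibrations]{Hamiltonian fibrations over torsion-free bases split in complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Hamiltonian fibration with closed fiber, over a finite complex with torsion-free homology, has the integral cohomology groups and the complex cobordism groups of a product. Over an arbitrary finite complex the same holds away from the torsion primes of the base.
\end{abstract}

\maketitle

\section{Main definition and main theorem}

\subsection{Hamiltonian fibrations}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2m$, let $B$ be a finite connected CW complex with base point $b_0$, and let $P\to B$ be a bundle with fiber $M=P_{b_0}$ and structure group $\Ham(M,\omega)$. After thickening $B$ to a manifold, $P$ carries a closed $2$-form $\Omega$ which extends the symplectic forms of the fibers~\cite[\S2.1]{LM}. Such a coupling form is the starting point of the Floer homology of families~\cite{Hut}, \cite[Appendix~A]{BO}, and for the zero Hamiltonian the critical set of the parametrized action functional is $P$ itself. We ask whether homology can distinguish $P$ from $B\times M$.

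\subsection{Splitting}
Let $E$ be a ring spectrum.

\medskip
\noindent{\bf Main Definition.} \emph{The fibration $P$ \emph{splits over $E$} if the unit map $\Sigma^\infty M_+\to E\wedge M_+$ extends to $\Sigma^\infty P_+$.}
\medskip

An extension, combined with the projection to $B$, gives a map $\Sigma^\infty P_+\to E\wedge(B\times M)_+$. By induction on the cells of $B$ it induces additive isomorphisms
$$
E_*(P)\cong E_*(B\times M),\qquad E^*(P)\cong E^*(B\times M).
$$
Moreover $E^*(P)\to E^*(M)$ is onto. For $E=H\Q$ this is the notion of \emph{c-splitting} from~\cite{LM}.

There is a single obstruction to splitting. The connecting map $P/M\to\Sigma M_+$ defines a class $\delta\in\pi_{-1}(W)$, where $W$ is the smash product of $M_+$ with the Spanier--Whitehead dual of $P/M$. The fibration splits over $E$ if and only if the Hurewicz image $\delta_E\in E_{-1}(W)$ vanishes.

\begin{example}\label{ex:moore}
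A generator of $\pi_1(PU(p))=\Z/p$ defines a Hamiltonian $\CP^{p-1}$-bundle over $B=S^2\cup_pe^3$. The hyperplane class transgresses to a generator of $H^3(B;\Z)=\Z/p$, so this bundle does not split over $H\F_p$.
\end{example}

\subsection{The splitting theorem}
For $B=S^2$, rational splitting was proved by Lalonde, McDuff and Polterovich~\cite{LMP,Mc} using Seidel's representation~\cite{Sei}. Lalonde and McDuff~\cite{LM} treated several other bases and asked whether it always holds. Abouzaid, McLean and Smith~\cite{AMS1} proved splitting over every complex oriented theory for $B=S^2$, and Bai and Pomerleano~\cite{BP} did so for products of Grassmannians. Bai, Pomerleano and Xu~\cite{BPX} obtained splitting over any field when $B$ is a stably rational variety, and away from certain primes when $B$ is a monotone, enumeratively rationally connected symplectic manifold. These integral results use holomorphic spheres in the base. We show that no geometric structure on the base is needed.

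\medskip
\noindent{\bf Main Theorem.} \emph{Let $P\to B$ be a Hamiltonian fibration with closed connected fiber over a finite connected CW complex, and let $\tau$ be the order of the torsion subgroup of $\bigoplus_{j\ge2}H_j(B;\Z)$. Then $P$ splits over every complex oriented ring spectrum in which $\tau$ is invertible. In particular, if $H_*(B;\Z)$ is torsion-free, there are additive isomorphisms}
$$
H^*(P;\Z)\cong H^*(B;\Z)\otimes H^*(M;\Z),\qquad MU^*(P)\cong MU^*(B\times M).
$$

There is no assumption on $M$, whose homology may have arbitrary torsion. Example~\ref{ex:moore} shows that the hypothesis on $\tau$ cannot be dropped at any prime. The case $E=H\Q$ answers the question of Lalonde and McDuff. Further consequences are listed in Appendix~\ref{app:ex}.

\subsection{The method}
We extend a splitting over one cell at a time, using \emph{continuous} maps from families of nodal rational curves to $B$. Pseudoholomorphic sections split $P$ over any such family which contains a constant smooth member (Proposition~\ref{prop:GW}). This step uses the virtual classes of~\cite{AMS1,AMS2}, as well as the idea from~\cite{AMS1} of working only in the class of a constant section. The parameter space is made part of a symplectic target, much as it is replaced by its cotangent bundle in~\cite{BO}.

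The main new point is topological (Proposition~\ref{prop:top}). An attaching map is a family of $2$-spheres. We prove that, if the attaching map is null-homologous, then this family bounds among nodal curves in Morava $E$-theory. The reason is that its class is torsion, and that it comes from a free algebra over the genus zero Deligne--Mumford operad, whose completed Morava $E$-homology has no torsion.

\section{Proof of the main theorem}

\subsection{Morava $E$-theory}
Fix a prime $p$ and $n\ge1$. Let $R$ be the Morava $E$-theory of height $n$, a complex oriented $E_\infty$-ring with $R_*=W(\F_{p^n})[[u_1,\dots,u_{n-1}]][u^{\pm1}]$. Let $L$ denote $K(n)$-localization, and put
$$
R^\vee_*(X):=\pi_*L(R\wedge X_+),\qquad R_k:=R/(p^k,u_1^k,\dots,u_{n-1}^k).
$$
An $R$-module is \emph{finite free} if it is a finite sum of shifts of $R$. We use the following facts.
\begin{itemize}
\item[(E1)] The map $R_*(X)\to (R_k)_*(X)$ factors through $R^\vee_*(X)$. For a finite $R$-module $V$, the map $\pi_*V\to\prod_k\pi_*(V\wedge_RR_k)$ is injective. If $V$ is any sum of shifts of $R$, then $\pi_*LV$ is the completion of a free $R_*$-module, hence is torsion-free~\cite{HS}.
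\item[(E2)] If $V$ is finite free, so is the extended power $L\big((V^{\wedge_Rk})_{h\Sigma_k}\big)$ for every $k$~\cite[\S3]{Rezk}.
\end{itemize}

\begin{lemma}\label{lem:MU}
If $P$ splits over $R$ for every $n$, then $\delta_{MU}$ vanishes in $MU_{-1}(W)_{(p)}$.
\end{lemma}

\begin{proof}
We use the theorems of Landweber and Morava, see~\cite[\S3.3 and Appendix~B]{Rav}. The comodule $MU_*(W)_{(p)}$ has a finite filtration whose quotients are shifts of $MU_{*(p)}/I_i$, with $I_i=(p,v_1,\dots,v_{i-1})$ and $I_0=0$. The primitives of such a quotient form $\Z_{(p)}$ if $i=0$ and $\F_p[v_i]$ if $i>0$. Take $n$ larger than all the $i$ which occur, so that these primitives inject into $R_*/I_i$. The class $\delta_{MU}$ is primitive. If it is nonzero, it gives a nonzero primitive in one of the quotients. The functor $R_*\otimes_{MU_*}-$ is exact on comodules and takes $MU_*(W)$ to $R_*(W)$, so $\delta_R\neq0$.
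\end{proof}

The modules $R\wedge(P_b)_+$ form a local system $\cV$ of $R$-modules on $B$, with colimit $R\wedge P_+$. A splitting over $R$ is a map from $\cV$ to a constant local system which is the identity at $b_0$. Thus \emph{$P$ splits over $R$ if and only if $\cV$ is trivial}.

\subsection{Families of rational curves}\label{sec:families}
Let $\cH_N$ be the space of pairs $(C,\sigma)$, where $C\subset\CP^N$ is a connected nodal curve of arithmetic genus zero and $\sigma\in C$ is a smooth point. Its components are smooth quasi-projective varieties, and so are those of the universal curve $\pi:\cC_N\to\cH_N$~\cite[Theorem~2]{FP}.

Let $\cS_N(B)$ be the space of triples $(C,\sigma,F)$ with $(C,\sigma)\in\cH_N$ and $F:(C,\sigma)\to(B,b_0)$ continuous, where the maps $F$ are topologized by the Hausdorff distance between their graphs. We put $\cS(B):=\bigcup_N\cS_N(B)$. A \emph{family} is a map from a finite connected complex $Z$ to some $\cS_N(B)$. Choosing an embedding $Z\subset\C^q$, we regard $Z$ as a compact subset of $\cH_N\times\C^q$, and we still write $\pi$ for the universal curve over this product. The family then amounts to a continuous map $F:\pi^{-1}(Z)\to B$ with $F\circ\sigma\equiv b_0$.

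We call a finite complex \emph{minimal} if it has one $0$-cell, no $1$-cells, at least one $2$-cell, and zero cellular differential. The proof of the Main Theorem rests on the next two statements.

\begin{proposition}\label{prop:top}
Let $B$ be minimal, let $r\ge3$, and let $\alpha:S^{r-1}\to B$ be a based map which is zero in reduced homology, with adjoint $\tilde\alpha:S^{r-3}\to\Omega^2B$. There is a smooth curve $(C_0,\sigma)\cong(S^2,\infty)$ such that the map
$$
S^{r-3}\to\cS(B),\qquad t\mapsto(C_0,\sigma,\tilde\alpha(t))
$$
sends the reduced fundamental class to zero in $R^\vee_{r-3}(\cS(B))$.
\end{proposition}

\begin{proposition}\label{prop:GW}
Let $P\to B$ be a Hamiltonian fibration and let $Z$ be a family in $B$. Assume that for some $z_0\in Z$ the curve $\pi^{-1}(z_0)$ is smooth and $F$ is constant on it. Then $Z$ has a connected open neighborhood $Z^+\subset\cH_N\times\C^q$ such that $F$ extends to $F^+:\pi^{-1}(Z^+)\to B$ and $(F^+)^*\cV$ is trivial.
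\end{proposition}

\subsection{An operad of nodal curves}
Let $\cD(k)$ be the space of configurations $(z_i,r_i)_{1\le i\le k}$ with $z_i\in\C$, $r_i>0$ and
$$
|z_i|+r_i\le1,\qquad 2(r_i+r_j)\le|z_i-z_j|\quad(i\ne j).
$$
These spaces form a suboperad $\cD$ of the little $2$-discs operad. Halving the radii shows that the inclusion is an equivalence, so $\cD$-algebras are $E_2$-algebras. The marked points $\infty,\,\pm2,\,z_i,\,z_i+r_i$ embed $\cD(k)$ in $\oM_{0,2k+3}$. Let $\oD(k)$ be the closure. This is a variant of the models for the Deligne--Mumford operad in~\cite{DC,OV}.

\begin{lemma}\label{lem:operad}
The operad structure extends to $\oD$. The space $\oD(0)$ is a point and $\oD(1)$ is contractible. For $k\ge2$ the map $f:\oD(k)\to\oM_{0,k+1}$ which retains $\infty,z_1,\dots,z_k$ is a $\Sigma_k$-equivariant homotopy equivalence.
\end{lemma}

\begin{proof}
A point of $\oM_{0,2k+3}$ is determined by the ratios $(c-a)/(b-a)\in\CP^1$ of its triples of marked points other than $\infty$. It suffices to show that, for one ordering of each triple in a composite, the ratio extends continuously to $\oD(k)\times\oD(l)$. Suppose the second configuration is inserted in the $i$-th disc. The composite has \emph{outer} marked points $\zeta$, which come from the first configuration, and \emph{inner} ones $z_i+r_iw$, with $|w|\le1$. The function $\epsilon(\zeta):=r_i/(\zeta-z_i)$ is one of the ratios on $\oD(k)$, and the defining inequalities give
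\begin{equation}\label{eq:half}
|\epsilon(\zeta)|\le\tfrac12 .
\end{equation}
Ratios of three outer or three inner points are ratios on one of the factors. In the mixed cases we obtain
$$
\frac{\zeta-z_i}{\zeta'-z_i}\cdot\frac{1-\epsilon(\zeta)w}{1-\epsilon(\zeta')w}
\qquad\mbox{and}\qquad
\frac{\epsilon(\zeta)(w'-w)}{1-\epsilon(\zeta)w},
$$
which extend continuously by~\eqref{eq:half}. The operad axioms follow by density.

For $s\in[0,1]$ let $e_s:=(0,s)\in\oD(1)$ and $h_s(c):=e_s\circ c\circ(e_s,\dots,e_s)$, so that $h_1$ is the identity. Each ratio of $h_0(c)$ is either constant or equal to a ratio of three centers of $c$. Hence $h_0$ is constant for $k=1$. For $k\ge2$ the map $f$ is onto and $f\circ h_0=f$, so $h_0=j\circ f$ for an equivariant section $j$ of $f$.
\end{proof}

Let $\cO$ be the product of $\oD$ with the little $\infty$-discs operad. The second factor has contractible spaces and only serves to make the $\Sigma_k$-actions free. There is a diagonal morphism $\cD\to\cO$.

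Algebras and their morphisms are understood up to coherent homotopy~\cite{HA}. A \emph{nonunital} algebra is an algebra over the operad with arity zero removed. Since $\cD(0)$ and $\cO(0)$ are points, adjoining a unit, $T\mapsto\bS\vee T$, identifies nonunital algebras in spectra with augmented ones. We write $\Ind$ for the left adjoint of the restriction from $\cO$-algebras to $\cD$-algebras. It preserves colimits and free algebras, and commutes with adjoining a unit. We also write $\bS[X]:=\Sigma^\infty X_+$.

If $B$ is minimal, its $2$-cells give a basis $x_1,\dots,x_b$ of $\pi_2(B)$. The \emph{weight} of a class is the sum of its coordinates. The components of positive weight form a nonunital $\cD$-algebra $\Omega^2_+B\subset\Omega^2B$.

\begin{lemma}\label{lem:X}
For minimal $B$ there are a nonunital $\cO$-algebra $X$ in spaces, a morphism of nonunital $\cD$-algebras $\Omega^2_+B\to X$, and a map $X\to\cS(B)$ with the following property. On the component of $\gamma\in\pi_2(B)$, the composite $\Omega^2_+B\to\cS(B)$ is homotopic to $f\mapsto(C_0,\sigma,f\cdot f_{-\gamma})$, where $C_0$ is a fixed smooth curve and $f_{-\gamma}\in\Omega^2B$ is a fixed map of class $-\gamma$.
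\end{lemma}

\begin{proof}
Let $\cA$ be the space of pairs $(f,D)$, where $f\in\Omega^2_+B$ is viewed as a map on the unit disc and $D$ is an effective divisor in the open disc whose degree is the weight of $f$. This is a nonunital $\cD$-algebra. The projection $\cA\to\Omega^2_+B$ is an equivalence, because symmetric powers of a disc are contractible. Let $X$ be the realization of the nonunital bar construction $X_j=\cO\circ\cD^{\circ j}\circ\cA$. It is an $\cO$-algebra and receives a morphism from $\cA$.

For $c\in\oD(k)$ with $k\ge1$, let $C_c$ be the corresponding stable curve and $\sigma$ its marked point $\infty$. The coordinate $(z-z_i)/r_i$ is a cross ratio, so it extends to a map $C_c\to\CP^1$ which is an isomorphism on one component and contracts the others. Each contracted subtree carries a marked point other than $z_i$ and $z_i+r_i$, so by~\eqref{eq:half} its image has modulus at least $2$. The inverse therefore embeds the closed unit disc in the smooth part of $C_c$. In the same way $z$ identifies $\{|z|\ge2\}\cup\{\infty\}$ with a disc around $\sigma$. These $k+1$ discs are disjoint, and a component which contains none of them has at least three nodes.

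A point of $X_j$ determines $c\in\oD(k)$ and, after composing the inner levels, $k$ elements $(f_i,D_i)$ of $\cA$. Let $\gamma$ be the sum of the classes of the $f_i$. Define $F:C_c\to B$ to be $f_i$ on the $i$-th disc, a fixed representative of $-\gamma$ sending $\sigma$ to $b_0$ on the disc around $\sigma$, and $b_0$ elsewhere. Let $D$ be the sum of the $D_i$ in $C_c$. The line bundle $\Lambda:=\omega_{C_c}(2\sigma+2D)$ has positive degree on every component. Hence it is very ample, and the spaces $H^0(C_c,\Lambda)$ form a vector bundle on $X_j$.

Inserting an element of $\cD(l)$, $l\ge1$, in a disc of $c$ replaces two marked points in that disc by $2l$ others, and does not change the curve. The data $(C_c,\sigma,D,F)$ are therefore preserved by all simplicial operators, up to canonical isomorphisms. These isomorphisms are compatible with one another, since on the dense set of smooth curves they are the identity of $\CP^1$.

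Let $\widetilde X_j$ consist of the points of $X_j$ together with a surjection $\C^{N+1}\to H^0(C_c,\Lambda)$, in the limit over $N$. Then $\widetilde X_j\to X_j$ is a bundle with contractible fibers. The surjection embeds $C_c$ in $\CP^N$, which gives maps $\widetilde X_j\to\cS(B)$ that commute with the simplicial operators. We obtain $X\simeq|\widetilde X_\bullet|\to\cS(B)$. For the last assertion, lift $f\in\Omega^2_+B$ to $\widetilde X_0$ by taking for $c$ the identity, for $D$ a multiple of the origin, and a fixed surjection.
\end{proof}

\subsection{Free algebras}

\begin{lemma}\label{lem:free}
The free $\cO$-algebra in $K(n)$-local $R$-modules on a finite free module $V$ has torsion-free homotopy groups.
\end{lemma}

\begin{proof}
By (E1) and Lemma~\ref{lem:operad} it suffices to prove that
\begin{equation}\label{eq:layer}
L\big(((\oM_{0,k+1})_+\wedge V^{\wedge_Rk})_{h\Sigma_k}\big)
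\end{equation}
is finite free for $k\ge2$. We use Yuzvinsky's basis~\cite{Yuz}. The space $\oM_{0,k+1}$ is an equivariant deformation retract of the minimal De Concini--Procesi model of the braid arrangement. The boundary divisors of this model give line bundles $\ell_I$, indexed by the subsets $I\subset\{1,\dots,k\}$ with $|I|\ge2$ and permuted by $\Sigma_k$. A $\Z$-basis of $H^*(\oM_{0,k+1};\Z)$ consists of the monomials
$$
\mu=\prod_{I\in\mathcal F}c_1(\ell_I)^{m_I},\qquad 1\le m_I\le \nu(I)-2.
$$
Here any two members of $\mathcal F$ are nested or disjoint, so that $\mathcal F$ is a forest with leaves $1,\dots,k$, and $\nu(I)$ is the number of children of $I$. The group $\Sigma_k$ permutes this basis. The stabilizer $G_\mu$ of $\mu$ is the automorphism group of the forest labelled by the $m_I$.

The bundle $\bigoplus_I\ell_I^{\oplus m_I}$ is $G_\mu$-equivariant. Its Euler class in Borel $R$-cohomology is a $G_\mu$-map $R\wedge(\oM_{0,k+1})_+\to\Sigma^{\deg\mu}R$, with trivial action on the target. Choosing one $\mu$ in each orbit, we obtain by adjunction a $\Sigma_k$-map
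$$
R\wedge(\oM_{0,k+1})_+\longrightarrow\bigvee_\mu\ (\Sigma_k/G_\mu)_+\wedge\Sigma^{\deg\mu}R .
$$
It is an equivalence, because by the Atiyah--Hirzebruch spectral sequence the nonequivariant Euler classes form a basis of $R^*(\oM_{0,k+1})$. Thus~\eqref{eq:layer} is a finite sum of shifts of the modules $L\big((V^{\wedge_Rk})_{hG_\mu}\big)$. The group $G_\mu$ is a product of iterated wreath products of symmetric groups, acting on the leaves. These modules are therefore obtained from $V$ by iterating smash products and extended powers, and they are finite free by (E2).
\end{proof}

If $A$ is an $E_2$-ring and $x\in\pi_0A$, there is an $E_2$-ring $A[x^{-1}]$ under $A$ with
\begin{equation}\label{eq:loc}
\pi_*(A[x^{-1}])=(\pi_*A)[x^{-1}].
\end{equation}
It is characterized by the property that $\Map(A[x^{-1}],T)$ is the union of those components of $\Map(A,T)$ which invert $x$~\cite[\S7.5]{HA}.

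For minimal $B$ we put $K:=\prod_{j\ge2}K(H_j(B;\Z),j)$. The tautological map $B\to K$ is injective on homology, and it kills every homotopy class with zero Hurewicz image.

\begin{lemma}\label{lem:rational}
Let $B$ be minimal. Assume $\bS[\Omega^2B]\simeq A[x^{-1}]$, where $x$ has augmentation $1$, and assume $H\Q\wedge\Ind A$ is a free $\cO$-algebra over $\Q$. Then the map
$$
\pi_*(\Ind A)\otimes\Q\longrightarrow\pi_*(\Ind\bS[\Omega^2K])\otimes\Q
$$
is injective.
\end{lemma}

\begin{proof}
Both algebras are augmented through the map from $K$ to a point. Let $T\to T'$ be the induced map of rational augmentation ideals. After subtracting from each generator its augmentation, we see that $T$ is a free nonunital algebra.

Let $QT$ denote the derived indecomposables. Killing the operations of arity larger than $k$ gives a natural tower $T\to\cdots\to T_k\to T_{k-1}\to\cdots\to T_0=0$, in which the fiber of $T_k\to T_{k-1}$ is
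$$
\mathrm{gr}_kT=(\cO(k)_+\wedge(QT)^{\wedge k})_{h\Sigma_k},
$$
see~\cite{HH}. For a free algebra this is the truncation by arity, so $\pi_*T$ injects into $\prod_k\pi_*T_k$.

For simply connected $Y$, the $E_2$-indecomposables of $\bS[\Omega^2Y]$ are naturally $\Sigma^{-2}\Sigma^\infty Y$, compare~\cite{BM}. Indeed, augmented maps to a trivial square-zero extension $\bS\vee V$ are $E_2$-maps $\Omega^2Y\to\Omega^\infty V$, that is, based maps $Y\to\Omega^\infty\Sigma^2V$. Indecomposables are unchanged by $\Ind$. They are also unchanged by inverting $x$, which becomes invertible in any such extension. Therefore
$$
\pi_iQT=\widetilde H_{i+2}(B;\Q),\qquad\pi_iQT'=\widetilde H_{i+2}(K;\Q),
$$
and $\pi_*\mathrm{gr}_kT\to\pi_*\mathrm{gr}_kT'$ is injective for all $k$.

We claim that $\pi_*\mathrm{gr}_kT'\to\pi_*T'_k$ is injective. Let $\varphi:K\to K$ be multiplication by $2^j$ on the $j$-th factor. It acts on $H_d(K;\Q)$ by $2^d$. The homology of $\cO(k)$ is even, so each eigenvalue of $\varphi$ on $\pi_i\mathrm{gr}_kT'$ has the form $2^d$ with $d\equiv i\pmod2$. By induction the same holds on $\pi_iT'_k$. The connecting maps $\pi_{i+1}T'_{k-1}\to\pi_i\mathrm{gr}_kT'$ commute with $\varphi$, so they vanish. This proves the claim.

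Given $0\ne t\in\pi_*T$, take the least $k$ for which $t$ is nonzero in $\pi_*T_k$. There it comes from a nonzero element of $\pi_*\mathrm{gr}_kT$, so its image in $\pi_*T'_k$ is nonzero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:top}}
We follow the cells of $B$ by attaching $E_2$-cells, in the spirit of~\cite{GKRW}. Let $B_0\subset B_1\subset\dots\subset B_l=B$, where $B_0$ is the $2$-skeleton and $B_{j+1}=B_j\cup_{\alpha_j}e^{r_j}$, the cells being ordered by dimension. Put $\alpha_l:=\alpha$ and $r_l:=r$. Each $\alpha_j$ is null-homologous in $B_j$. Let $[\alpha_j]\in\pi_{r_j-3}\bS[\Omega^2B_j]$ be the image under $\tilde\alpha_j$ of the reduced fundamental class, and let $x:=x_1\cdots x_b$.

We construct nonunital $\cD$-algebras $A_j^+$ in spectra, with morphisms $A_j^+\to\bS[\Omega^2_+B_j]$, such that $A_j:=\bS\vee A_j^+$ has the following properties.
\begin{itemize}
\item[(a)] The induced map $A_j[x^{-1}]\to\bS[\Omega^2B_j]$ is an equivalence.
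\item[(b)] The $\cO$-algebras $H\Q\wedge\Ind A_j$ and $L(R\wedge\Ind A_j)$ are free on finite free modules, over $\Q$ and in $K(n)$-local $R$-modules respectively.
\end{itemize}
To check (a) we use the recognition principle for double loop spaces. For an $E_2$-ring $T$ it gives
\begin{equation}\label{eq:recog}
\Map(\bS[\Omega^2B_j],T)\simeq\Map_*(B_j,\mathrm B^2\GL_1T).
\end{equation}
Let $A_0^+$ be free on $x_1,\dots,x_b$. Then (b) is clear, and (a) holds because for $j=0$ the right hand side of~\eqref{eq:recog} is $(\GL_1T)^b$.

Suppose $A_j^+$ has been constructed. By (a) and~\eqref{eq:loc}, some multiple $x^e[\alpha_j]$ lifts to $\pi_*A_j$. Multiplying once more by $x$, we may assume that $e\ge1$ and that the lift $a_j$ lies in $\pi_*A_j^+$. Since $\bS[\Omega^2_+B_j]$ is a summand of $\bS[\Omega^2B_j]$, the image of $a_j$ in the former is the class of the translated sphere $x^e\cdot\tilde\alpha_j$.

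The class $[\alpha_j]$ vanishes in $\bS[\Omega^2K]$, where $K$ is formed from $B_j$. By Lemma~\ref{lem:rational}, the image of $a_j$ in $\pi_*\Ind A_j$ is therefore torsion. By (b) and Lemma~\ref{lem:free},
\begin{equation}\label{eq:vanish}
a_j=0\quad\mbox{in}\quad\pi_*L(R\wedge\Ind A_j).
\end{equation}

If $j<l$, let $A_{j+1}^+$ be obtained from $A_j^+$ by attaching an $E_2$-cell along $a_j$. The translate by $x^e$ of the new cell of $B_{j+1}$ is a null-homotopy of $x^e\cdot\tilde\alpha_j$, and it defines the morphism to $\bS[\Omega^2_+B_{j+1}]$. Both algebras in (b) change by attaching a cell along a null class, which adds one free generator. So (b) persists.

By~\eqref{eq:recog}, the extensions of a morphism $\bS[\Omega^2B_j]\to T$ to $\bS[\Omega^2B_{j+1}]$ form the space of null-homotopies of $[\alpha_j]$ in $T$. Its extensions to $A_{j+1}[x^{-1}]$ form the space of null-homotopies of $x^e[\alpha_j]$. The comparison map is multiplication by the unit $x^e$, which is an equivalence. So (a) persists as well.

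Finally take $j=l$. The spectrum $\Ind A_l^+$ is a summand of $\Ind A_l$, so by~\eqref{eq:vanish} the class $a_l$ vanishes in $\pi_*L(R\wedge\Ind A_l^+)$. With $X$ as in Lemma~\ref{lem:X}, the morphism $A_l^+\to\bS[\Omega^2_+B]\to\bS[X]$ factors through $\Ind A_l^+$. Hence the sphere $x^e\cdot\tilde\alpha$ has zero reduced class in $R^\vee_*(X)$. Its image in $\cS(B)$ is homotopic to $t\mapsto(C_0,\sigma,\tilde\alpha(t))$, because the factor $f_{-\gamma}$ cancels $x^e$.
\hfill$\square$

\subsection{Proof of Proposition~\ref{prop:GW}}

\subsubsection{A smooth model}
We replace $B$ by an open subset of a Euclidean space, over which $P$ is smooth and carries a coupling form $\Omega$. The map $F$, together with the constant map $b_0$ on the whole section $\sigma$, extends to a neighborhood of $\pi^{-1}(Z)$. Since $\pi$ is proper, this neighborhood contains the closure of $C^+:=\pi^{-1}(Z^+)$, where $Z^+\supset Z$ is the interior of a compact connected submanifold of codimension zero. The union of $\sigma$ and $\pi^{-1}(z_0)$ is a neighborhood deformation retract. After a homotopy, which does not affect the conclusion, we may thus assume that the extension $F^+$ is smooth and equal to $b_0$ on two open sets:
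\begin{itemize}
\item a tubular neighborhood $\Theta$ of $\sigma(Z^+)$, which is a disc bundle over $Z^+$;
\item the set $\pi^{-1}(U)$, for a ball $U\ni z_0$ over which the curves are smooth.
\end{itemize}

Let $P^+:=(F^+)^*P\to C^+$. Choose fiberwise compatible almost complex structures on $P$ and pull them back. On the $\Omega$-horizontal spaces of $P^+$, lift the complex structure of $C^+$. This defines an almost complex structure $J$ for which $P^+\to C^+$ is holomorphic, and which is a product over $\pi^{-1}(U)$. It is tamed by the sum of $\Omega$ and a large multiple of a K\"ahler form on $C^+$. By Lemma~\ref{lem:closed}, after replacing $Z^+$ and $U$ by their products with a ball, $(P^+,J)$ is an open subset of a closed symplectic manifold $Y$ with a tame almost complex structure.

\subsubsection{The moduli space}
Let $\oM$ be the compact space of genus zero stable maps to $Y$ with two marked points, in the class of a constant section $\pi^{-1}(z_0)\times\{\mathrm{pt}\}$. Let $\cU\subset\oM$ consist of the maps with image in $P^+$ which have zero $\Omega$-area, whose projection to $Z^+$ has zero K\"ahler area, and whose projection to $\CP^N$ has the same degree as $\pi^{-1}(z_0)$. These numerical conditions are locally constant, so $\cU$ is open. Every map in $\cU$ lies over a single point of $Z^+$. The resulting map $\cU\to Z^+$ is proper, because $\oM$ is compact and $P^+\to Z^+$ is proper.

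Let $\cU_1\subset\cU$ be the open subset where the first marked point lies over $\Theta$. Since $P^+|_\Theta=\Theta\times M$, evaluation at the two marked points is a proper map
$$
\mathrm{ev}:\cU_1\longrightarrow\cN:=(\Theta\times M)\times_{Z^+}P^+ .
$$
The space $\cN$ is the open disc bundle of a complex line bundle over $M\times P^+$.

Choose a small open ball $U_1\subset\pi^{-1}(U)$ disjoint from $\Theta$, and let $\cN_0\subset\cN$ be the set where the second point lies over $U_1$. Then $\cN_0\cong M\times M\times\mathbb B$ for an open ball $\mathbb B$. A stable map in $\mathrm{ev}^{-1}(\cN_0)$ takes values in $\pi^{-1}(z)\times M$ for some $z\in U$. It has degree one on the first factor and zero area on the second, so it is a constant section with two distinct marked points. It has no automorphisms. It is also regular, since its linearized operator is the Dolbeault operator of an extension of a trivial bundle by $T\CP^1$. Thus $\mathrm{ev}$ maps $\mathrm{ev}^{-1}(\cN_0)$ diffeomorphically onto $\Delta\times\mathbb B$, where $\Delta\subset M\times M$ is the diagonal. In particular the virtual dimension of $\oM$ is $d=\dim\cN-2m$.

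\subsubsection{The correspondence}
The map $\mathrm{ev}$ extends to a continuous map from $\oM$ to the one-point compactification $\cN^\bullet$, sending the complement of $\cU_1$ to infinity. Theorem~\ref{thm:AMS} and Poincar\'e duality give a class
$$
\kappa\in\widetilde R_d(\cN^\bullet)\cong R^{2m}(\cN)\cong R^{2m}(M\times P^+).
$$
By the second part of that theorem, the restriction of $\kappa$ to $\cN_0\simeq M\times M$ is $\Delta_!(v)$ for a unit $v\in R^0(M)$. Poincar\'e duality on $M$ turns $\kappa$ into a map of $R$-modules $R\wedge P^+_+\to R\wedge M_+$. On a fiber over $U_1$ this map is the cap product with $v$, which is an equivalence. Since $C^+$ is connected, it trivializes $(F^+)^*\cV$.
\hfill$\square$

\subsection{Proof of the Main Theorem}
It suffices to show that $\delta_{MU}$ vanishes after localization at each prime $p\nmid\tau$. Indeed, it is then killed by a power of $\tau$, and so is its image under any complex orientation. By Lemma~\ref{lem:MU}, we have to prove that $\cV$ is trivial for such $p$ and every $n$.

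\subsubsection{Reduction to minimal complexes}
The structure group is connected, so $P$ extends over $2$-cells which kill $\pi_1(B)$. Attaching them adds a free summand to $H_2$ and does not change the higher homology. We may thus assume that $B$ is simply connected and that $H_*(B;\Z_{(p)})$ is free.

We build a $\Z_{(p)}$-homology equivalence $B'\to B$, starting from a point. Suppose $B'$ has dimension less than $r$, has zero cellular differential, and the map is an isomorphism on $\Z_{(p)}$-homology in degrees less than $r$. The $p$-local Hurewicz theorem gives
$$
\pi_r(B,B')\otimes\Z_{(p)}\cong H_r(B,B';\Z_{(p)})\cong H_r(B;\Z_{(p)}).
$$
Attach $r$-cells along elements of $\pi_r(B,B')$ which give a basis. Their boundaries vanish in $H_{r-1}(B';\Z_{(p)})$, hence in the free group $H_{r-1}(B';\Z)$. The process stops at $r=\dim B$. The map $P|_{B'}\to P$ is a $\Z_{(p)}$-homology equivalence, so we may replace $B$ by $B'$. Adding a wedge summand $S^2$ with the trivial fibration, we may assume that $B$ is minimal.

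\subsubsection{The $2$-skeleton}
This is a wedge of $2$-spheres, so it is covered by~\cite{AMS1}. It also follows from Proposition~\ref{prop:GW}. Map a pair of lines to $S^2$ with degrees $1$ and $-1$, smooth it to a conic, and deform the resulting map of degree zero to a constant. This is a family over an interval, so $\cV$ is trivial over the first line.

\subsubsection{The inductive step}
Let $B=B'\cup_\alpha e^r$ with $r\ge3$, where $B'$ is minimal and $\alpha$ is null-homologous. Let $s'$ be a trivialization of $\cV$ over $B'$. It extends over the complement of the center of $e^r$. Let $s''$ be a trivialization of the pullback of $\cV$ to the closed disc $D^r$. Write $\cE$ for the endomorphism algebra of $R\wedge M_+$, which is a finite $R$-module. Then $s'(s'')^{-1}$ is a class in $\cE^0(S^{r-1})$. Let $o\in\pi_{r-1}\cE$ be its reduced part. The trivialization $s'$ extends over $B$ if $o=0$. By (E1) it suffices to show, for every $k$, that $o$ lies in the ideal
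$$
\mathfrak a_k:=\ker\big(\pi_*\cE\to\pi_*(\cE\wedge_RR_k)\big).
$$

By Proposition~\ref{prop:top} and (E1), the sphere $t\mapsto(C_0,\sigma,\tilde\alpha(t))$ has zero reduced class in $(R_k)_*(\cS(B'))$. Homology has compact supports, so this sphere is a subcomplex $S^{r-3}\subset Z$ of a family in $B'$ for which
\begin{equation}\label{eq:bounds}
[S^{r-3}]=0\quad\mbox{in}\quad(R_k)_{r-3}(Z).
\end{equation}
We extend it to a family in $B$ over $\widehat Z:=Z\cup D^{r-2}$. Over the disc the curve is $C_0$ and the map is
$$
D^{r-2}\times S^2\longrightarrow D^{r-2}\wedge S^2\cong D^r\longrightarrow B.
$$
Over the base point of $S^{r-3}$ this map is constant. Proposition~\ref{prop:GW} therefore gives a trivialization $s$ of $(F^+)^*\cV$ over $\pi^{-1}(\widehat Z^+)$.

Choose an open neighborhood $Z'\subset\widehat Z^+$ of $Z$ so small that the image of $C':=\pi^{-1}(Z')$ misses the center of $e^r$. Then $t:=s's^{-1}$ is a class in $\cE^0(C')$. On $S^{r-3}\times S^2$ we write
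$$
t=t_0+t_1a+t_2b+t_3ab,\qquad t_i\in\pi_*\cE,
$$
where $a$ and $b$ are the reduced generators of the two spheres. The map $\pi:C'\to Z'$ is a proper holomorphic map of complex manifolds, so it has a Gysin map $\pi_!$ in $\cE$-cohomology. Along $S^{r-3}$ it is a submersion, and there $\pi_!$ is integration over the fiber. The classes $\sigma^*t$ and $\pi_!t$, which are defined on all of $Z'$, thus restrict on $S^{r-3}$ to
$$
t_0+t_1a\qquad\mbox{and}\qquad[\CP^1](t_0+t_1a)+t_2+t_3a,
$$
where $[\CP^1]\in\pi_2R$ is the class of the fiber. Pairing them with~\eqref{eq:bounds} gives $t_1\in\mathfrak a_k$, and then $t_3\in\mathfrak a_k$.

The class $s(s'')^{-1}$ is defined on $D^{r-2}\times S^2$, so it has the form $w_0+w_1b$. The collapse $S^{r-3}\times S^2\to S^{r-1}$ has degree $\pm1$. Hence $\pm o$ is the coefficient of $ab$ in
$$
s'(s'')^{-1}=t\cdot(w_0+w_1b),
$$
which equals $t_3w_0\pm t_1w_1\in\mathfrak a_k$. As $k$ was arbitrary, $o=0$.
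\hfill$\square$

\appendix

\section{Examples}\label{app:ex}

\subsection{Bases}
Every Hamiltonian fibration splits over $H\Z$ and over $MU$ when the base is a closed simply connected $4$-manifold, a smooth complete intersection of any degree, or a product of circles and closed oriented surfaces. For symplectic $4$-manifolds, even rational splitting was left open in~\cite{LM}.

\subsection{Families of projective manifolds}
Let $P\to B$ be a smooth projective morphism with connected fibers, over a smooth simply connected complex variety. It is a Hamiltonian fibration~\cite[\S2.1]{LM}. Deligne's degeneration theorem~\cite{Del} therefore holds for $P$ with coefficients in $\F_p$ whenever $H_*(B;\Z)$ has no $p$-torsion, and with integer coefficients when $H_*(B;\Z)$ is torsion-free. This does not contain the theorem of~\cite{BPX} on stably rational bases, whose homology may have torsion.

\subsection{Compact groups}
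Let a compact connected Lie group $G$ act on $M$ in a Hamiltonian way. Applied to the skeleta of $BG$, the Main Theorem shows that $H^*_G(M;\F_p)\to H^*(M;\F_p)$ is onto if $H_*(BG;\Z)$ has no $p$-torsion; compare~\cite{BP}. If there is $p$-torsion, this fails for the flag manifold of $G$~\cite{Bor}. The case $G=\mathrm{Spin}(7)$, $p=2$ shows that the hypothesis on torsion is needed even for $3$-connected bases.

\section{Virtual classes and closed targets}

We record the result on virtual classes that we use, and a lemma which allows us to apply it to an open target.

\begin{theorem}[Abouzaid--McLean--Smith~\cite{AMS1,AMS2}]\label{thm:AMS}
Let $Y$ be a closed symplectic manifold with a tame almost complex structure. Let $\oM$ be the space of genus zero stable maps with two marked points in a given homology class, and let $d$ be its virtual dimension.
\begin{enumerate}
\item Every continuous map $g$ from $\oM$ to a finite complex $T$ determines a class $g_*[\oM]\in R_d(T)$, naturally in $T$.
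\item Let $V\subset\oM$ be an open set of regular maps with smooth domain and no automorphisms, and assume $V$ is the interior of a compact manifold. Then the collapse $\oM\to V^\bullet$ sends $[\oM]$ to an $R$-orientation of $V$.
\end{enumerate}
\end{theorem}

In these references $\oM$ is presented as $s^{-1}(0)/G$, where the compact Lie group $G$ acts with finite stabilizers on a manifold and $s$ is an equivariant section of a vector bundle; see also~\cite{HiS}. The class $[\oM]$ is Poincar\'e dual to the pullback of the Thom class by $s$. It lives on an arbitrarily small neighborhood of $s^{-1}(0)$, to which $g$ extends. The duality is Cheng's~\cite{Cheng}, which holds for orbifolds with $K(n)$-local coefficients. Along $V$ the action is free and $s$ is locally a projection, so $[\oM]$ generates the local homology at each point of $V$, as stated in~(2).

\begin{lemma}\label{lem:closed}
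Let $J$ be an almost complex structure on a manifold $X$, and let $X_0\subset X$ be open and relatively compact. Assume $J$ is tamed by a closed $2$-form near the closure of $X_0$. Then, for some ball $\mathbb B\subset\C^l$, the manifold $(X_0\times\mathbb B,J\oplus i)$ is an open subset of a closed symplectic manifold with a tame almost complex structure.
\end{lemma}

\begin{proof}
We may assume that $X$ is compact with boundary, with the closure of $X_0$ in its interior, and that the form tames $J$ on all of $X$. After a small perturbation and a rescaling the form is integral. It is then the pullback of a Fubini--Study form by a smooth map to a projective space~\cite{NR}. Let $g:X\to G$ be the product of this map, of a map to a complex Grassmannian classifying $(TX,J)$, and of a smooth embedding in another projective space. If the last two factors carry small symplectic forms, then $g^*\omega_G$ tames $J$. Thus $g$ is a symplectic embedding, whose normal bundle $\nu$ satisfies $\nu\oplus TX\cong g^*TG$.

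Let $S\to G$ be the tautological bundle of the Grassmannian, so that $g^*S\cong TX$. Choose a complex bundle $\xi\to G$ with $\xi\oplus TG\cong S\oplus\C^l$, where $l>\dim X$. By minimal coupling, $Y:=\mathbb P(\xi\oplus\C)$ has a symplectic form for which $(G,\omega_G)$ is a symplectic submanifold with normal bundle $\xi$. The normal bundle $\nu\oplus g^*\xi$ of $X$ in $Y$ is stably trivial of rank $l$, hence trivial. By the symplectic neighborhood theorem, a neighborhood of the closure of $X_0$ in $Y$ is a product with a ball. The structure $J\oplus i$ is tame there. After shrinking the ball it extends to a tame structure on $Y$, because the tame complex structures on a symplectic vector space form a contractible set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS1} M.~Abouzaid, M.~McLean, I.~Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

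\bibitem{AMS2} M.~Abouzaid, M.~McLean, I.~Smith, \emph{Gromov--Witten invariants in complex oriented generalised cohomology theories}, arXiv:2307.01883.

\bibitem{BP} S.~Bai, D.~Pomerleano, \emph{Equivariant formality in complex-oriented theories}, preprint (2024).

\bibitem{BPX} S.~Bai, D.~Pomerleano, G.~Xu, \emph{Cohomological splitting over rationally connected bases}, arXiv:2406.00931.

\bibitem{BM} M.~Basterra, M.~Mandell, \emph{Homology of $E_n$ ring spectra and iterated $THH$}, Algebr. Geom. Topol. 11 (2011).

\bibitem{Bor} A.~Borel, \emph{Sous-groupes commutatifs et torsion des groupes de Lie compacts connexes}, T\^ohoku Math. J. 13 (1961).

\bibitem{BO} F.~Bourgeois, A.~Oancea, \emph{The index of Floer moduli problems for parametrized action functionals}, Geom. Dedicata 165 (2013).

\bibitem{Cheng} M.~C.~Cheng, \emph{Poincar\'e duality in Morava $K$-theory for classifying spaces of orbifolds}, preprint (2013).

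\bibitem{Del} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem{DC} G.~Drummond-Cole, \emph{Homotopically trivializing the circle in the framed little disks}, J. Topol. 7 (2014).

\bibitem{FP} W.~Fulton, R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2, AMS, 1997.

\bibitem{GKRW} S.~Galatius, A.~Kupers, O.~Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem{HH} J.~Harper, K.~Hess, \emph{Homotopy completion and topological Quillen homology of structured ring spectra}, Geom. Topol. 17 (2013).

\bibitem{HiS} A.~Hirschi, M.~Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, Selecta Math. 30 (2024).

\bibitem{HS} M.~Hovey, N.~Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999), no.~666.

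\bibitem{Hut} M.~Hutchings, \emph{Floer homology of families I}, Algebr. Geom. Topol. 8 (2008).

\bibitem{LM} F.~Lalonde, D.~McDuff, \emph{Symplectic structures on fiber bundles}, Topology 42 (2003); with erratum, arXiv:math/0010275.

\bibitem{LMP} F.~Lalonde, D.~McDuff, L.~Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. 135 (1999).

\bibitem{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Mc} D.~McDuff, \emph{Quantum homology of fibrations over $S^2$}, Internat. J. Math. 11 (2000).

\bibitem{NR} M.~S.~Narasimhan, S.~Ramanan, \emph{Existence of universal connections}, Amer. J. Math. 83 (1961).

\bibitem{OV} A.~Oancea, D.~Vaintrob, \emph{The Deligne--Mumford operad as a trivialization of the circle action}, preprint (2020).

\bibitem{Rav} D.~Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, Princeton, 1992.

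\bibitem{Rezk} C.~Rezk, \emph{The congruence criterion for power operations in Morava $E$-theory}, Homology Homotopy Appl. 11 (2009).

\bibitem{Sei} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem{Yuz} S.~Yuzvinsky, \emph{Cohomology bases for the De Concini--Procesi models of hyperplane arrangements and sums over trees}, Invent. Math. 127 (1997).

\end{thebibliography}

\end{document}
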